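# Algebraic stacks of finite cohomological dimension have enough perfect complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quasi-coherent derived category of a quasi-compact quasi-separated algebraic stack of finite cohomological dimension is compactly generated by perfect complexes. This covers every such stack with affine stabilizers in characteristic zero, and answers a question of Drinfeld and Gaitsgory. We also treat derived stacks with bounded structure sheaf in characteristic zero. In arbitrary characteristic, we determine which Noetherian stacks with affine stabilizers and separated diagonal have compactly generated derived category. The method extends Petit's construction of compact generators for deformation quantization modules.

## 1. Introduction

All algebraic stacks are quasi-compact and quasi-separated. We write $D(X)$ for the unbounded derived category of complexes with quasi-coherent cohomology, and $D_Z(X)$ for the subcategory of objects supported on a closed subset $Z$. The stack $X$ is *concentrated* if it has finite cohomological dimension for quasi-coherent sheaves. Equivalently, $\mathcal O_X$ is compact in $D(X)$.

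Drinfeld and Gaitsgory proved that a stack of finite type with affine stabilizers over a field of characteristic zero (a *QCA stack*) is concentrated. They asked whether perfect complexes always generate $D(X)$ [DG, 0.3.3].

### Previous results

Compact generation was known for:

- schemes [TT, Ne96, BV];
- quotients of quasi-projective schemes by linear actions in characteristic zero [BFN];
- stacks with quasi-finite separated diagonal, and $\mathbb Q$-stacks that are étale-locally quotients of quasi-affine schemes by $\mathrm{GL}_n$ [HR17];
- QCA stacks with affine diagonal and linearly reductive stabilizers at closed points [AHR];
- stacks in positive characteristic with affine diagonal whose stabilizers have tori as reduced identity components [AHHR];
- regular stacks that are concentrated [Ha] or have quasi-finite diagonal [La].

It fails if a geometric point of positive characteristic has $\mathbb G_a$ in its stabilizer [HNR, Theorem 1.1]. A stack with no such point is *well stabilized*.

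For general singular stacks, the best results gave only the weaker property of dualizability. This was proved for QCA stacks in [DG]. Stefanich [St] proved it for well stabilized Noetherian stacks with affine stabilizers and separated diagonal. He also identified the step missing for compact generation: the passage from a closed substack to its formal completion.

### New results

**Theorem A.** *Let $X$ be a concentrated algebraic stack and $Z\subset |X|$ a closed subset with quasi-compact complement. Then $D_Z(X)$ is compactly generated by the perfect complexes supported on $Z$. In particular, $D(X)=\operatorname{Ind}\operatorname{Perf}(X)$.*

The hypothesis is necessary, since the last equality makes $\mathcal O_X$ compact. Every $\mathbb Q$-stack with affine stabilizers is concentrated [HR15, Theorem C], so Theorem A answers the question of Drinfeld and Gaitsgory.

**Theorem B.** *Let $X$ be a Noetherian algebraic stack with affine stabilizers and separated diagonal. Then $D(X)$ is compactly generated if and only if $X$ is well stabilized. In that case every $D_Z(X)$ is compactly generated.*

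**Theorem C.** *The conclusion of Theorem A holds for derived algebraic stacks almost of finite type over a field of characteristic zero that have affine stabilizers and bounded structure sheaf. In particular, it holds for all quasi-smooth QCA stacks.*

We do not treat derived stacks with unbounded structure sheaf.

By Neeman's localization theorem [Ne92], Theorem A extends Thomason–Trobaugh localization to all concentrated stacks. That is, there is a fibre sequence of nonconnective K-theory spectra
$$\mathbb K(\operatorname{Perf}_Z X)\to \mathbb K(\operatorname{Perf}X)\to \mathbb K(\operatorname{Perf}(X\smallsetminus Z)).$$

### Method

Petit [Pe] considers a formal deformation $\mathcal A_X$ of the structure sheaf of a variety. A generator on the special fibre need not deform, so he pushes it forward instead. The result is perfect because $\mathcal O_X$ is the cone of $\hbar$ on $\mathcal A_X$. It generates by adjunction and Nakayama's lemma.

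We apply this idea to the formal neighbourhood of a closed substack $Z\subset X$. The cone of $\hbar$ should become a Koszul complex, but in general this exists only on charts. Three observations overcome the difficulty.

1. Up to quasi-isomorphism, the Koszul complex depends only on a fixed finite thickening $Z_n$ (§3).
2. The data defining it exist globally on a flat cover $Y\to Z_n$ whose pushforward preserves coherence. In characteristic zero we obtain $Y$ by *enlarging* the stabilizer (§4).
3. Perfect complexes extend across $Z$ by an analogue of the fact that a compact perturbation of a Fredholm operator is Fredholm (§6).

## 2. Conventions and standard facts

We regard $D(X)$ as a stable ∞-category. The functors $f^*$, $f_*$ and $\otimes$ on it are derived. A set of objects *generates* if its right orthogonal for $\operatorname{RHom}$ is zero. A *chart* is a smooth morphism from an affine scheme.

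**(F1)** See [HR17, §§2, 4]. A stack is concentrated if and only if its perfect complexes are compact. Concentrated morphisms are stable under composition and base change, and the property is fppf local on the target. Representable morphisms are concentrated. A morphism to an affine scheme is concentrated if and only if its source is. For concentrated $f$, the functor $f_*$ preserves colimits and boundedness, and satisfies flat base change and the projection formula.

**(F2)** Let $j\colon U\to X$ be a quasi-compact open immersion with complement $Z$. The inclusion of $D_Z(X)$ has a right adjoint $\Gamma_Z=\Gamma_Z\mathcal O_X\otimes-$, which fits into triangles
$$\Gamma_ZF\to F\to j_*j^*F.$$
Thus $M\otimes F=0$ whenever $M\in D_Z(X)$ and $\Gamma_ZF=0$.

If $X$ is affine and $K$ is the Koszul complex on equations for $Z$, then $K\otimes F=0$ implies $\Gamma_ZF=0$ [BN, §6]. In the Noetherian case, $K$ is a finite extension of shifts of $\mathcal O_Z$-modules. This gives *Nakayama's lemma*: for a closed immersion $i\colon Z\to X$ of Noetherian stacks, $i^*F=0$ implies $\Gamma_ZF=0$.

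**(F3)** Let $X$ be Noetherian. Quasi-coherent sheaves are unions of coherent subsheaves, and coherent sheaves extend from open substacks [LM, §15]. For $E\in D^b_{\rm coh}(X)$, the functors $\operatorname{Ext}^i(E,-)$ commute with filtered colimits of quasi-coherent sheaves. Such an $E$ is perfect if and only if it has finite Tor-dimension on charts.

**(F4)** Let $X$ be Noetherian and let $Z$ be the reduced closure of a point $\xi$. *Shrinking* $X$ will mean removing a proper closed subset of $Z$. After shrinking, $Z$ is a gerbe over an integral Noetherian affine scheme [Ry11a, Appendix B].

## 3. Pushing generators forward

Let $X$ be a Noetherian stack and $Z$ a closed substack with ideal $I$. Assume that $I/I^2$ is locally free of rank $e$ on $Z$. Let $Z_n$ be the closed substack defined by $I^n$.

**Proposition 3.1.** *There is an integer $n\ge2$ with the following property. Suppose we are given a concentrated stack $Y$ together with:*

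- *(a) a faithfully flat concentrated morphism of finite type $\pi\colon Y\to Z_n$ such that $\pi_*$ preserves $D^b_{\rm coh}$;*
- *(b) a set of vector bundles $W$ that generates $D(Y)$;*
- *(c) a vector bundle $V$ of rank $e$ on $Y$ and a surjection $s\colon V\to I\mathcal O_Y$.*

*Then $D_Z(X)$ is generated by perfect complexes that are compact in $D(X)$.*

*Proof.* **Choice of $n$.** Cover $Z$ by finitely many charts $\operatorname{Spec}A\to X$ on which $I$ is generated by $e$ elements $u_1,\dots,u_e$. These form a basis of $IA/I^2A$. Let $K$ be their Koszul complex, with $K_i=\bigwedge^iA^e$. For $n>e$, the modules $I^{n-i}K_i$ form a subcomplex $K^{(n)}$.

As observed by Serre [Se, IV.A.3], $K^{(n)}$ is acyclic for large $n$. Indeed, it is the degree $n$ part of the Koszul complex of the Rees algebra $\bigoplus_j I^jt^j$ on $u_1t,\dots,u_et$. The homology of that complex is finitely generated and killed by the irrelevant ideal, so it vanishes in large degrees.

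Fix one such $n\geq2$ for all the chosen charts. Put $\bar A=A/I^nA$ and $\bar K=K/K^{(n)}$. Then $\bar K$ is a complex of $\bar A$-modules, and $K\to\bar K$ is a quasi-isomorphism over $A$.

**A global truncated Koszul complex.** Let $f\colon Y\to X$ be the composite. Define a complex $E$ of coherent sheaves on $Y$ by
$$E_i=\textstyle\bigwedge^iV\big/I^{n-i}\bigwedge^iV\qquad(0\le i\le e),$$
with differential given by contraction with $s$.

Let $f_A\colon Y_A\to\operatorname{Spec}A$ be the base change to one of our charts, and let $\operatorname{Spec}C\to Y_A$ be a surjective chart. Then $C$ is faithfully flat over $\bar A$. Choose $v_i\in V(C)$ with $s(v_i)=u_i$. The map $V(C)/I\,V(C)\to IC/I^2C$ is a surjection of projective modules of rank $e$, hence an isomorphism. Since $IC$ is nilpotent, the $v_i$ form a basis of $V(C)$. Therefore $E|_C\cong\bar K\otimes_{\bar A}C$.

For $M\in D(A)$, computing with a K-flat representative now gives
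$$H^i(E\otimes f_A^*M)|_C\;\cong\;H^i(\bar K\otimes_AM)\otimes_{\bar A}C\;\cong\;H^i(K\otimes_AM)\otimes_{\bar A}C.\tag{1}$$

**Perfectness.** For $W$ as in (b), put $P_W=f_*(W^\vee\otimes E)$. By (a), this is bounded coherent, and it is supported on $Z$. For an $A$-module $M$, (F1) gives
$$P_W|_A\otimes_A M\simeq f_{A*}(W^\vee\otimes E\otimes f_A^*M).$$
By (1), the right side lies in cohomological degrees $\ge-e$. So $P_W$ has finite Tor-dimension and is perfect.

**Compactness and generation.** For $F\in D(X)$, the projection formula gives
$$\operatorname{RHom}_X(P_W^\vee,F)\simeq\operatorname{RHom}_Y(W,E\otimes f^*F).$$
The right side preserves colimits because $Y$ is concentrated, so $P_W^\vee$ is compact. If it vanishes for every $W$, then $E\otimes f^*F=0$. By (1) and faithful flatness, $K\otimes_AF|_A=0$ on every chosen chart. Hence $\Gamma_ZF=0$ by (F2). ∎

## 4. Closed points in characteristic zero

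**Proposition 4.1.** *Let $X$ be of finite type over a field $k$ of characteristic zero. Let $x\in X(k)$ be a point that lifts to a chart, with stabilizer $G$. Assume that $Z=BG\to X$ is a closed immersion. Then $D_Z(X)$ is generated by compact perfect complexes.*

The group $G$ need not be reductive or affine.

*Proof.* Every coherent sheaf on $BG$ is locally free, so Proposition 3.1 provides an integer $n$. We construct the data (a)–(c).

**Step 1: a transversal chart.** Let $T'\to X$ be a chart with a $k$-point $t$ above $x$. The scheme $T'_Z=T'\times_XZ$ is smooth over $k$. Choose functions $z_1,\dots,z_d$ on $T'$ that restrict to étale coordinates on $T'_Z$ centred at $t$.

The morphism $T'\to X\times\mathbb A^d$ is smooth at $t$ by the fibrewise criterion. Indeed, its fibre over $x$ is the composite of a $G$-torsor over $T'_Z$ with $z\colon T'_Z\to\mathbb A^d$. Passing to $z=0$ and localizing, we obtain a chart $\operatorname{Spec}A\to X$ with $A/IA=k$.

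Put $\bar A=A/I^nA$ and $T=\operatorname{Spec}\bar A$. Then $T$ is a finite local $k$-scheme with closed point $t$, and $p\colon T\to Z_n$ is smooth and surjective. Choose minimal generators $u_1,\dots,u_e$ of the maximal ideal $I\bar A$.

**Step 2: the automorphism group of the chart.** The stack $[\mathbb A^e/\mathrm{GL}_e]$ classifies rank $e$ vector bundles with a map to $\mathcal O$. So $p$ and $(u_i)\colon\bar A^e\to\bar A$ define a morphism
$$c\colon T\to Z_n\times[\mathbb A^e/\mathrm{GL}_e].$$
For a $k$-algebra $R$, let $\tilde G(R)$ be the automorphism group of $T_R$ over this stack. Its elements are pairs $(\varphi,\alpha)$, where $\varphi\in\operatorname{Aut}_R(T_R)$ and $\alpha\colon c_R\Rightarrow c_R\circ\varphi$ is a 2-isomorphism. This is a variant of the group of bisections of a groupoid.

The functor $\operatorname{Aut}(T)$ is an affine algebraic group. Over it, $\tilde G$ is the Weil restriction of the finitely presented algebraic space $\operatorname{Isom}(c,c\circ\varphi^{\rm univ})$ along the finite flat map $T\times\operatorname{Aut}(T)\to\operatorname{Aut}(T)$. Hence $\tilde G$ is a group algebraic space of finite presentation over $k$ [Ry11b, §3]. By the theorems of Artin and Cartier, it is a smooth algebraic group.

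Being reduced, $\tilde G$ fixes $t$. Restricting the first component of $\alpha$ to $t$ therefore defines a homomorphism $\rho\colon\tilde G\to G$.

**Step 3: $\rho$ is surjective.** To check this we may assume that $k$ is algebraically closed. An element $g\in G(k)$ is a $k$-point of $T\times_{Z_n}T$. The first projection is smooth and $T$ is Artin local, so it has a section through $g$. This section consists of a $k$-morphism $\varphi\colon T\to T$ and an isomorphism $p\Rightarrow p\varphi$ extending $g$.

Since $p\cong p\varphi$, the elements $\varphi^*u_i$ also generate the maximal ideal $I\bar A$. Thus $\varphi^*\colon\bar A\to\bar A$ is surjective, and hence bijective. The two minimal generating systems $(u_i)$ and $(\varphi^*u_i)$ differ by an element of $\mathrm{GL}_e(\bar A)$. This supplies the second component of $\alpha$, and so gives a preimage of $g$.

**Step 4: the cover.** By Chevalley's theorem, there is an affine closed subgroup $H\subset\tilde G$ with $\tilde G/H$ proper. Put $Y=[T/H]$. The isomorphisms $\alpha$ descend $c$ to $Y$. We obtain a smooth surjection $\pi\colon Y\to Z_n$ and a rank $e$ bundle $V$ with a map $s\colon V\to\mathcal O_Y$. The image of $s$ is $I\mathcal O_Y$, as can be checked on $T$. This is (c).

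The stack $BH$ is concentrated, and finite-dimensional representations generate $D(BH)$ [HR15, Theorems A and B]. Since $Y\to BH$ is affine, $Y$ is concentrated and (b) holds.

It remains to prove (a). The stack $Y\times_{Z_n}T$ is representable over $Y$, hence concentrated. So $\pi$ is concentrated by (F1). We have $\pi^{-1}(Z)=BH$, so every coherent sheaf on $Y$ is a finite extension of finite-dimensional representations $W$ of $H$. By flat base change along $\operatorname{Spec}k\to BG$, it suffices to show that $R\Gamma([G/H],W)$ has finite-dimensional total cohomology.

Let $N=\ker(\rho|_H)$, and let $N_u$ be its unipotent radical. The morphism $[G/H]\to G/\rho(H)$ is a base change of $BH\to B\rho(H)$. Its higher direct images of $W$ are therefore vector bundles with fibres
$$H^i(N,W)=H^i(\operatorname{Lie}N_u,W)^{N/N_u}.$$
These are finite-dimensional and vanish for $i>\dim N_u$. By Step 3, $\tilde G/H$ surjects onto $G/\rho(H)$, so the latter is proper. The Leray spectral sequence now proves (a). ∎

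## 5. Toral points

Call a point *toral* if its geometric stabilizer contains a torus with finite quotient. Equivalently, the reduced identity component of the stabilizer is a torus. This property of groups passes to closed subgroups.

**Proposition 5.1.** *Let $\xi$ be a toral point of a Noetherian stack $X$, with reduced closure $Z$. After shrinking, every point of $Z$ is toral and $D_Z(X)$ is generated by compact perfect complexes.*

*Proof.* Shrink so that $I/I^2$ is locally free and $Z$ is a gerbe over an integral affine scheme $S_0$, with function field $\kappa$. Over a finite extension $k/\kappa$, the generic fibre $Z_\kappa$ becomes $BG$, where $G$ contains $\mathbb G_m^r$ with finite quotient.

The morphism $B_k\mathbb G_m^r\to Z_\kappa$ is finite and faithfully flat. It is a local complete intersection, because finite field extensions and algebraic groups over fields are. After shrinking, it spreads out to a morphism with the same properties,
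$$\pi_1\colon Y_1=B_S\mathbb G_m^r\to Z,$$
where $S$ is finite over $S_0$. In particular, every point of $Z$ is toral. Quasi-coherent sheaves on $Y_1$ have no higher cohomology.

We lift $\pi_1$ successively to finite flat morphisms $Y_m\to Z_m$. By [Ol, Theorem 1.4] and base change for the cotangent complex, the obstruction to passing from $m$ to $m+1$ lies in
$$\operatorname{Ext}^2_{Y_1}\big(L_{Y_1/Z},\,\pi_1^*(I^m/I^{m+1})\big).$$
This group vanishes because $L_{Y_1/Z}$ is perfect of amplitude $[-1,0]$.

Put $Y=Y_n$, with $n$ as in Proposition 3.1. Then (a) holds. Filtering by powers of $I$ shows that $Y$ has cohomological dimension zero. Vector bundles lift from $Y_1$ to $Y$, since the obstructions lie in $H^2$ of quasi-coherent sheaves.

Lift $\pi_1^*(I/I^2)=I\mathcal O_Y/I^2\mathcal O_Y$ to a bundle $V$. By the vanishing of $H^1$, the quotient map $V\to I\mathcal O_Y/I^2\mathcal O_Y$ lifts to $V\to I\mathcal O_Y$. This lift is surjective because $I\mathcal O_Y$ is nilpotent, which proves (c).

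Finally, lift the characters of $\mathbb G_m^r$ to line bundles $W$ on $Y$. A nonzero quasi-coherent sheaf on $Y$ has a nonzero subsheaf killed by $I$, so it receives a nonzero map from some $W$. The functors $\operatorname{RHom}(W,-)$ are t-exact, so the $W$ generate $D(Y)$. This proves (b), and Proposition 3.1 applies. ∎

## 6. Extending perfect complexes

The usual localization theorem assumes that the ambient category is compactly generated, so it cannot be used to glue the preceding results. We give a direct argument instead. The use of $P\oplus P[1]$ goes back to [TT, Ne92], and [Ef, Proposition 3.3] is a categorical relative of Lemma 6.2.

**Lemma 6.1.** *Let $j\colon U\to X$ be an open immersion of Noetherian stacks. Every object of $D^b_{\rm coh}(U)$ extends to an object of $D^b_{\rm coh}(X)$.*

*Proof.* Let $Z=X\smallsetminus U$. We first show that a map $E\to M$, with $E\in D^b_{\rm coh}(X)$ and $M\in D_Z(X)$ bounded, factors through a bounded coherent complex supported on $Z$.

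Induct on the length of $M$, and let $H^b(M)$ be its top cohomology sheaf. By (F3), the map $E\to H^b(M)[-b]$ factors through $N[-b]$ for a coherent subsheaf $N$. Let $E_1$ be the fibre of $E\to N[-b]$. The map $E_1\to M$ lifts to $\tau^{<b}M$. By induction it factors through a bounded coherent complex $N_1$ supported on $Z$. Then $E\to M$ factors through the pushout $E\sqcup_{E_1}N_1$, which is an extension of $N[-b]$ by $N_1$.

Coherent sheaves extend, so it remains to see that extendable objects are closed under cones. Let $E,F\in D^b_{\rm coh}(X)$ and $g\colon j^*E\to j^*F$. The obstruction to extending $g$ is the composite $E\to j_*j^*F\to\Gamma_ZF[1]$. It factors through $N[1]$ for some bounded coherent $N$ supported on $Z$. Replacing $F$ by the cone of $N\to F$ kills the obstruction and does not change $j^*F$. ∎

**Lemma 6.2.** *Let $X$ be concentrated and let $U\subset X$ be a quasi-compact open substack with complement $Z$. Assume that $D_Z(X)$ is generated by perfect complexes. Let $\mathrm{ev}\colon E\otimes E'\to\mathcal O_X$ be a map in $D(X)$ whose restriction to $U$ is the evaluation pairing $P\otimes P^\vee\to\mathcal O_U$ of a perfect complex $P$. Then $P\oplus P[1]$ extends to a perfect complex on $X$.*

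*Proof.* Let $\eta\in H^0(U,E'\otimes E)$ be the coevaluation of $P$. By (F2), there is an exact sequence
$$H^0(X,E'\otimes E)\to H^0(U,E'\otimes E)\xrightarrow{\partial}H^1(X,E'\otimes\Gamma_ZE).$$
The object $\Gamma_ZE$ is a filtered colimit of perfect complexes supported on $Z$, and $R\Gamma(X,-)$ preserves colimits. So $\partial\eta$ comes from $H^1(X,E'\otimes N)$ for some map $N\to\Gamma_ZE$, with $N$ perfect and supported on $Z$.

Let $q\colon E\to E_1$ be the cofibre of $N\to E$. It is an isomorphism on $U$. The composite $N\to\Gamma_ZE\to\Gamma_ZE_1$ is zero, so $(1\otimes q)\eta$ extends to a map $\eta_1\colon\mathcal O_X\to E'\otimes E_1$. Define
$$\theta\colon E\xrightarrow{1\otimes\eta_1}E\otimes E'\otimes E_1\xrightarrow{\mathrm{ev}\otimes1}E_1,\qquad Q=\operatorname{cone}(q-\theta).$$
The triangle identity gives $\theta|_U=q|_U$. Hence $Q|_U\simeq P\oplus P[1]$.

To see that $Q$ is perfect, restrict to a chart $\operatorname{Spec}A$. There $E_1$ is a filtered colimit of perfect complexes $M_\alpha$. The map $\eta_1$ factors through some $E'\otimes M_\alpha$, so $\theta$ factors through $M_\alpha$. In the Verdier quotient $D(A)/\operatorname{Perf}(A)$, the map $\theta$ is therefore zero, while $q$ is invertible. So $Q|_A$ vanishes in the quotient. Since $\operatorname{Perf}(A)$ is thick, $Q|_A$ is perfect. ∎

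## 7. Proof of Theorem A

Let $\xi$ be a point of a Noetherian stack $X$, with reduced closure $Z$. Call $F\in D_Z(X)$ *$\xi$-primary* if $\Gamma_{Z'}F=0$ for every closed $Z'\subsetneq Z$.

Call $\xi$ *visible* if, for every nonzero $\xi$-primary $F$, there are a closed subset $Z'\subsetneq Z$ and a perfect complex $P$ on $U=X\smallsetminus Z'$, supported on $Z\cap U$, such that
$$R\Gamma(U,P\otimes F)\ne0.$$
A nonzero $\xi$-primary complex remains so after shrinking. Visibility can therefore be checked after shrinking, and toral points are visible by Proposition 5.1.

**Proposition 7.1.** *If $X$ is of finite type over $\mathbb Z$, then every point $\xi$ of characteristic zero is visible.*

*Proof.* We make $\xi$ into a closed point by base change. Shrink so that $Z$ is a gerbe over $S_0=\operatorname{Spec}\Lambda_0$, where $\Lambda_0$ is a Noetherian domain with fraction field $\kappa$. Choose a finite extension $k/\kappa$ and a $k$-point $x$ of $Z_\kappa$ that lifts to a chart of $X$. Choose a finite $\Lambda_0$-subalgebra $\Lambda\subset k$ with $\Lambda\otimes_{\Lambda_0}\kappa=k$, and put $S=\operatorname{Spec}\Lambda$.

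The stack $Z_S=Z\times_{S_0}S$ is closed in $X\times_{\mathbb Z}S$ and finite over $X$. Its generic fibre over $S$ is the closed substack
$$BG_x\subset X_k=X\times_{\mathbb Z}\operatorname{Spec}k.$$

Let $F\neq0$ be $\xi$-primary, and let $i\colon Z\to X$ be the inclusion. By Nakayama's lemma, $i^*F\ne0$. For $0\ne b\in\Lambda_0$, the cone of $b$ on $\mathcal O_Z$ is supported on a proper closed subset of $Z$. By (F2), $b$ acts invertibly on $i^*F$. Thus $F|_{Z_\kappa}\ne0$, and so $x^*F\ne0$.

Let $F_k$ be the pullback of $F$ to $X_k$. We have shown that $\Gamma_{BG_x}F_k\ne0$. By Proposition 4.1, there is a perfect complex $P_k$ on $X_k$, supported on $BG_x$, with $R\Gamma(X_k,P_k\otimes F_k)\ne0$.

Next we spread out $P_k$. Coherent sheaves on $X_k$ extend to $X\times S$. By (F3), morphisms between bounded coherent complexes commute with the localization $-\otimes_{\Lambda_0}\kappa$. By induction on length, $P_k$ therefore extends to some $P'\in D^b_{\rm coh}(X\times S)$. Perfectness of $P'$, and its vanishing outside $Z_S$, can be tested on finitely many charts and hold after this localization. So both hold over $S_a=\operatorname{Spec}\Lambda[1/a]$ for some $0\ne a\in\Lambda_0$.

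Let $U$ be the complement in $X$ of the zero locus of $a$ in $Z$. Let $q\colon U\times S_a\to U$ be the projection, and put $P=q_*P'$. This complex is supported on $Z\cap U$. It is bounded coherent because the support of $P'$ is finite over $U$. It has finite Tor-dimension because $q$ is flat and affine. Hence $P$ is perfect.

For $0\ne b\in\Lambda_0$, the complex $q_*\operatorname{cone}(b\colon P'\to P')$ is supported on a proper closed subset of $Z\cap U$. Its tensor product with $F$ vanishes. Since $q$ is affine, $b$ acts invertibly on $P'\otimes q^*F$. This complex is thus the direct image of its restriction to $U_k$. As $BG_x\subset U_k$, we obtain
$$R\Gamma(U,P\otimes F)=R\Gamma(U\times S_a,P'\otimes q^*F)=R\Gamma(X_k,P_k\otimes F_k)\ne0.\qquad∎$$

Now let $X$ be concentrated. Call a closed subset $Z\subset|X|$ with quasi-compact complement *good* if $D_Z(X)$ is generated by perfect complexes supported on $Z$.

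**Lemma 7.2.** *Let $h\colon X\to X_0$ be affine, with $X_0$ Noetherian, and let $Z\subset|X_0|$ be closed. Suppose that $h^{-1}Z'$ is good for every closed $Z'\subsetneq Z$. If $Z$ is reducible, or is irreducible with visible generic point, then $h^{-1}Z$ is good.*

*Proof.* Let $F\in D_{h^{-1}Z}(X)$ be right orthogonal to all perfect complexes supported on $h^{-1}Z$. By adjunction and the hypothesis,
$$\Gamma_{h^{-1}Z'}F=0\quad\text{for all closed }Z'\subsetneq Z.\tag{2}$$

Suppose $Z=Z_1\cup Z_2$ with both subsets proper and closed. Outside $h^{-1}Z_1$, the complex $F$ agrees with $\Gamma_{h^{-1}Z_2}F=0$. Hence $F=\Gamma_{h^{-1}Z_1}F=0$.

Suppose instead that $Z$ has visible generic point $\xi$. By (2) and the projection formula, $h_*F$ is $\xi$-primary. Let $Z'\subsetneq Z$ be closed, and put $U_0=X_0\smallsetminus Z'$ and $U=h^{-1}U_0$. Let $P$ be a perfect complex on $U_0$ supported on $Z\cap U_0$.

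By Lemma 6.1, $P^\vee$ extends to some $E\in D^b_{\rm coh}(X_0)$. The complex $R\mathcal Hom(E,\mathcal O)$ has coherent cohomology, and its formation commutes with flat base change. Pull back the pairing $E\otimes R\mathcal Hom(E,\mathcal O)\to\mathcal O$ along $h$. Since $h^{-1}Z'$ is good, Lemma 6.2 gives a perfect complex $Q$ on $X$ with
$$Q|_U\simeq h^*P^\vee\oplus h^*P^\vee[1].$$
This $Q$ is supported on $h^{-1}Z$. By (2),
$$0=\operatorname{RHom}_X(Q,F)=\operatorname{RHom}_U(Q|_U,F|_U).$$
The last complex has $R\Gamma(U_0,P\otimes h_*F)$ as a direct summand. Visibility gives $h_*F=0$, and so $F=0$. ∎

*Proof of Theorem A.* By absolute Noetherian approximation [Ry23], we can write $X=\varprojlim X_\lambda$, with $X_\lambda$ of finite presentation over $\mathbb Z$ and affine transition maps. Every closed subset with quasi-compact complement is the preimage of a closed subset of $X_\lambda$ for all large $\lambda$.

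**Step 1: closed subsets in characteristic $p$.** Fix a prime $p$. Since $X$ is concentrated, its stabilizers in characteristic $p$ have identity component of multiplicative type [HR15, Theorems C and 1.2]. So its points of characteristic $p$ are toral. We claim that the same holds for $X_\lambda$ when $\lambda$ is large.

Pull back a surjective chart of one $X_\lambda$ to obtain compatible charts $T_\lambda$, with limit $T\to X$. Let $N_\lambda\subset T_\lambda$ be the set of points of characteristic $p$ whose image in $X_\lambda$ is not toral. By Proposition 5.1, the toral locus of $X_\lambda$ is a union of locally closed subsets. Hence $N_\lambda$ is compact Hausdorff in the constructible topology.

Affine morphisms induce closed immersions on stabilizers, so the $N_\lambda$ form an inverse system. The stabilizer of a geometric point of $X$ is the intersection of its stabilizers in the $X_\lambda$. By Noetherianity it equals one of them. Therefore $\varprojlim N_\lambda=\emptyset$, and compactness gives $N_\lambda=\emptyset$ for large $\lambda$. This proves the claim.

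Toral points are visible. Lemma 7.2 and Noetherian induction in $X_\lambda$ now show that every closed subset of $\{p=0\}\subset|X|$ with quasi-compact complement is good.

**Step 2: the general case.** Fix $\lambda$, and use Noetherian induction on closed subsets $Z\subset|X_\lambda|$. If $Z$ is irreducible with generic point of positive characteristic, its preimage is good by Step 1. In all other nonempty cases, Lemma 7.2 and Proposition 7.1 apply. ∎

## 8. Proof of Theorem B

Necessity is [HNR, Theorem 1.1]. Assume that $X$ is well stabilized. We follow the gluing strategy described in [St], using two results.

- $D(X)$ is dualizable [St, Theorem 1.0.1]. Hence so is its retract $D_Z(X)$.
- Let $\mathcal A\to\mathcal B\to\mathcal C$ be a short exact sequence of dualizable stable categories, whose functors have colimit-preserving right adjoints. If $\mathcal A$ and $\mathcal C$ are compactly generated, then so is $\mathcal B$ [Ef, Proposition 3.3].

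We first show that $X[1/N]$ is concentrated for some $N\ge1$. By [HR15, Theorem C], it suffices that all its stabilizers in positive characteristic be linearly reductive. By Noetherian induction, it is enough to find such an $N$ on a dense open subset of the closure of each point $\xi$. There are three cases.

- If $\xi$ has characteristic $p$, take $N=p$.
- If $\xi$ has characteristic zero and its geometric stabilizer contains $\mathbb G_a$, the same holds on a dense open subset of its closure. That subset has no points of positive characteristic, as $X$ is well stabilized.
- Otherwise, the geometric stabilizer is an extension of a finite constant group by a torus. This description spreads out, and we take $N$ to be the order of the finite group.

We now prove that $D_Z(X)$ is compactly generated, by Noetherian induction on $Z$. Let $\xi$ be a generic point of $Z$. There is an open $U\ni\xi$ such that $D_{Z\cap U}(U)$ is compactly generated. In characteristic zero, take $U=X[1/N]$ and use Theorem A. In positive characteristic, $\xi$ is toral by [HNR, Lemma 4.1], so we remove the other components of $Z$ and use Proposition 5.1.

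Replacing $U$ by $U\cup(X\smallsetminus Z)$ does not change this category. Then $Z'=X\smallsetminus U$ is a proper closed subset of $Z$. The second result above, applied to
$$D_{Z'}(X)\to D_Z(X)\to D_{Z\cap U}(U),$$
completes the induction. ∎

## 9. Proof of Theorem C

Let $X$ be as in Theorem C, over a field $k_0$. Its structure sheaf is compact. Pushforward between such stacks preserves colimits and boundedness, and satisfies base change and the projection formula [DG, §1.4].

Facts (F2)–(F4) also hold, with $Z$ a classical closed substack. Boundedness of $\mathcal O_X$ ensures three things that we used. Koszul complexes are bounded, which gives Nakayama's lemma. Perfect complexes are bounded coherent. Finally, $R\mathcal Hom(E,\mathcal O)$ commutes with flat base change for bounded coherent $E$.

The proofs of Lemmas 6.1, 6.2 and 7.2 use only these facts. The proof of Proposition 7.1, with $k_0$ in place of $\mathbb Z$, uses in addition Proposition 4.1. So, by Noetherian induction with $X_0=X$, it suffices to prove Proposition 4.1 for a bounded derived stack $X$ over $k$ with $G$ affine. We again enlarge the stabilizer.

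**Lemma 9.1.** *Let $H$ be an affine algebraic $k$-group, $M$ a finite-dimensional representation, and $a\in H^i(H,M)$ with $i\ge2$. There is a surjection of affine algebraic groups $H'\to H$ that kills $a$.*

*Proof.* A class of positive degree dies in an injective module containing $M$, and hence in a finite-dimensional submodule of it. So $a$ is the image, under connecting maps, of a class in $H^2(H,M')$ with $M'$ finite-dimensional. A regular cocycle for that class defines an extension $H'$ of $H$ by the vector group $M'$. The cocycle becomes a coboundary on $H'$. ∎

**The Koszul algebra.** Choose a chart $\operatorname{Spec}A\to X$ with a $k$-point above $x$, given by $\mathfrak m\subset\pi_0A$. After localizing, choose generators $u_1,\dots,u_e$ of $\mathfrak m$ that form a basis of $\mathfrak m/\mathfrak m^2$. Put
$$K=A\otimes_{k[u_1,\dots,u_e]}k,\qquad K_m=\tau_{\le m}K,\qquad \ell_m=L_{K_m/X}\otimes_{K_m}k.$$
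Then $K_0=k$, each $\pi_iK$ is finite-dimensional, and $K_m=K$ for large $m$.

By [Lu, §7.4], $K_{m+1}\to K_m$ is a square-zero extension, classified by a map $L_{K_m/K}\otimes k\to(\pi_{m+1}K)[m+2]$ that is an isomorphism on $\pi_{m+2}$. Consider the triangle
$$L_{K/X}\otimes k\to\ell_m\to L_{K_m/K}\otimes k.$$
Its first term has homotopy only in degrees $0$ and $1$. For $m=0$, its first map is injective on $\pi_1$, because $\pi_1(L_{K/X}\otimes k)$ embeds in
$$\pi_1(L_{K/A}\otimes k)=k^e\cong\mathfrak m/\mathfrak m^2=\pi_1L_{k/A}.$$
Hence $\pi_{m+2}\ell_m\cong\pi_{m+1}K$ for all $m\geq0$. Over a field, a map of complexes is determined up to homotopy by its effect on homotopy groups. We conclude:

> (∗) Any map $\ell_m\to M[m+2]$ that is an isomorphism on $\pi_{m+2}$ defines a square-zero extension of $\operatorname{Spec}K_m$ isomorphic to $\operatorname{Spec}K_{m+1}$ over $X$.

**Making it equivariant.** We construct, by induction on $m$, a surjection of affine groups $H\to G$ and an affine morphism $Y_m\to X\times BH$ with two properties:

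1. the classical truncation of $Y_m$ is $BH$, mapping by the graph of $BH\to BG\to X$;
2. $Y_m\times_{BH}\operatorname{Spec}k\simeq\operatorname{Spec}K_m$ over $X$.

Start with $H=G$ and $Y_0=BG$. Both properties are preserved by base change along $BH'\to BH$ for a surjection $H'\to H$.

Given $Y_m$, let $L$ be the restriction of $L_{Y_m/X\times BH}$ to $BH$. Its underlying complex is $\ell_m$. Put $M=\pi_{m+2}L$. The obstruction to splitting
$$M[m+2]\to\tau_{\le m+2}L\to\tau_{\le m+1}L$$
lies in $\operatorname{Hom}(\tau_{\le m+1}L,M[m+3])$. This group has a finite filtration by subquotients of $\operatorname{Ext}_H^{m+3-j}(\pi_jL,M)$ for $0\le j\le m+1$. All these Ext degrees are at least $2$. After finitely many applications of Lemma 9.1, we may assume that the obstruction vanishes.

We then have a map $L\to M[m+2]$ inducing the identity on $\pi_{m+2}$. Let $Y_{m+1}$ be the corresponding square-zero extension of $Y_m$ by $M[m+1]$ over $X\times BH$. Property 1 is unchanged, and property 2 follows from (∗).

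**The generators.** Take $m$ with $K_m=K$, and let $f\colon Y=Y_m\to X$ be the projection. The map $\operatorname{Spec}K\to Y$ is a smooth cover, so $f$ has finite Tor-dimension.

For a finite-dimensional representation $W$ of $H$, put $P_W=f_*(W^\vee\otimes\mathcal O_Y)$. The complex $W^\vee\otimes\mathcal O_Y$ is a finite extension of shifted finite-dimensional representations of $H$. As in Step 4 of Proposition 4.1, it follows that $P_W$ is bounded coherent and supported on $BG$. By the projection formula on charts, it has finite Tor-dimension. So it is perfect, and hence compact.

For $F\in D(X)$ we have
$$\operatorname{RHom}_X(P_W^\vee,F)\simeq\operatorname{RHom}_Y(W\otimes\mathcal O_Y,f^*F).$$
If this vanishes for all $W$, then $f^*F=0$, since $Y\to BH$ is affine. Thus $x^*F=0$, and Nakayama's lemma gives $\Gamma_{BG}F=0$. So the $P_W^\vee$ generate $D_{BG}(X)$, which proves Theorem C. ∎
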